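# Anderson localization of excitations in gapped many-body lattice systems with no conserved particle number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove localization of the low-energy excitations of a gapped, strongly disordered quantum system on $\mathbb Z^d$, $d\ge1$, whose finite-range interaction may create and destroy particles. More precisely, below any prescribed excitation energy and for weak enough interaction, the infinite-volume Hamiltonian has pure point spectrum with exponentially localized eigenvectors, and locally created excitations never spread. The result covers spin systems, lattice fermions and the anyons of the perturbed toric code.

## 1. Introduction. The many-body Hamiltonian on the lattice

**1A. The model.** We study the random Hamiltonian
$$
H=\sum_{x\in\mathbb Z^d}\omega_xn_x+\epsilon\sum_X\Phi_X. \tag{1.1}
$$
The $n_x$ are commuting projections, and $n_x=1$ means that there is a particle at $x$: a flipped spin, a fermion or an anyon. The energies $\omega_x\ge1$ are independent random variables. The $\Phi_X$ are arbitrary bounded terms of finite range. They can move particles, split and merge them, and create them from the vacuum. For small $\epsilon$ the ground state is gapped [Y04, BHM10]. The question is whether the excitations above the gap are localized.

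The paper has two aims.

• **First**, we answer this question at every fixed excitation energy and in every dimension. To our knowledge it was open even for the quantum Ising model in a random transverse field on $\mathbb Z^2$.

The earlier unconditional results rely on free fermions or on a conservation law. Localization is known for a fixed number of particles [CS09A, CS09B, AW09, KN13, FW15], and for the XY and Majorana chains [HSS12, BK12]. The closest results concern the random XXZ chain, which conserves the particle number. Its droplet spectrum was treated in [BW17, EKS18], and any fixed energy interval by Elgart and Klein [EK24]. Without conservation laws, Imbrie's theorem for chains [I16] assumes an unproved bound on level statistics, while the unconditional result of [DGHP24] excludes normal heat conduction but does not give localization. For the toric code [K03], localization of anyons by disorder was proposed in [WP11, SPIR11], on the basis of numerics and of effective models with a fixed number of anyons.

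• **Second**, we show that the two-particle multi-scale analysis (MSA) of Boutet de Monvel, Chulaevsky, Stollmann and Suhov [BCSS09] can be carried out in Fock space. We use two ideas of that work. The geometric resolvent inequality makes solutions subharmonic outside a few singular annuli, and a radial descent turns this into decay. Moreover, independence is needed only for *interactive* boxes, since the other boxes are handled by separation of variables.

Here a cluster of particles can change its size. However, after a unitary transformation it can neither vanish nor appear from nothing, and it carries energy at least $3/4$. This permits an induction on the energy in place of the particle number. Such an induction was used for the XXZ chain in [EK24]. The Hausdorff distance was introduced to the subject in [AW09].

*The paper is arranged as follows.*

▷ The rest of **this section** gives the hypotheses, the main theorem and the unitary transformation.

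▷ **Section 2** contains the resolvent bounds, including the radial descent.

▷ **Section 3** defines boxes in the configuration space and decouples their clusters.

▷ **Section 4** reduces the main theorem to a bound for pairs of boxes, which is proved in **Sections 5, 6 and 7**.

▷ **Sections 8 and 9** contain the two deferred proofs.

**1B. Notation.** We use the max-norm on $\mathbb Z^d$. A *box* is a product of $d$ finite intervals, and $\widehat X$ is the smallest box containing $X$. Connected sets are finite, nonempty and connected by nearest-neighbour edges. Thus $\operatorname{diam}\widehat X<|X|$ for connected $X$.

A *configuration* is a finite subset of $\mathbb Z^d$. Let $\mathcal H$ be the Hilbert space with an orthonormal basis $(\delta_B)$ indexed by configurations, and write $u(B)=\langle\delta_B,u\rangle$. Put
$$
n_x\delta_B=\mathbf 1_{x\in B}\,\delta_B,\qquad \mathcal N=\sum_xn_x,\qquad \sigma_x=1-2n_x,\qquad \tau_x\delta_B=\delta_{B\triangle\{x\}}.
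$$
The vectors $\delta_B$ with $B\subset\Lambda$ span $\mathcal H_\Lambda$, and those with $\emptyset\ne B\subset\Lambda$ span $\mathcal H'_\Lambda$.

The Hausdorff distance between nonempty configurations is $\rho(A,B)$, and "Lipschitz" refers to this metric. We write $\rho_A=\rho(A,\cdot)$ and $\rho_x=\rho_{\{x\}}$, with $\rho_x(\emptyset)=0$. Functions of the configuration act on $\mathcal H$ by multiplication.

**1C. Observables, interaction and random field.** To treat the three kinds of particles together, we assume that each finite $X\subset\mathbb Z^d$ carries a finite group $\mathcal G_X$ of unitaries on $\mathcal H$ with the following properties.

**(A1)** *Locality.* We have $\sigma_x\in\mathcal G_{\{x\}}$, and $\mathcal G_X\subset\mathcal G_Y$ if $X\subset Y$. Elements of $\mathcal G_X$ and $\mathcal G_Y$ commute if $X\cap Y=\emptyset$.

**(A2)** *Action on configurations.* For each $g\in\mathcal G_X$ there is $s(g)\subset X$ such that $g\delta_B$ is a multiple of $\delta_{B\triangle s(g)}$ for all $B$.

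**(A3)** *Particles outside a box act as a gauge transformation.* Let $\Lambda$ be a box and $F$ a configuration disjoint from it. There are phases $\theta(B)$, $B\subset\Lambda$, such that the isometry $\delta_B\mapsto\theta(B)\delta_{B\cup F}$ from $\mathcal H_\Lambda$ to $\mathcal H$ intertwines the action of $\mathcal G_\Lambda$.

Let $\mathcal A_X$ be the linear span of $\mathcal G_X$, and $\mathcal A$ the norm closure of $\bigcup_X\mathcal A_X$. For $O\in\mathcal A_X$ set
$$
|O|_X=\min\Big\{\sum|c_g|:\ O=\sum_{g\in\mathcal G_X}c_g\,g\Big\}.
$$
This norm is submultiplicative and does not increase with $X$. It dominates the operator norms on both $\ell^2$ and $\ell^1$.

**(D)** *Bounded interaction of finite range.* In (1.1), $X$ runs over the cubes of a fixed radius $r_0$. The operators $\Phi_X\in\mathcal A_X$ are self-adjoint and nonrandom, and $|\Phi_X|_X\le1$.

**(E)** *Regular random field.* The $\omega_x$ are i.i.d., bounded and at least $1$. Their density $p$ has bounded variation on $\mathbb R$.

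No translation invariance of $\Phi$ is required.

**Example 1 (spins).** Let $\mathcal G_X$ be generated by $\sigma_x,\tau_x$, $x\in X$. Then $\mathcal A_X$ consists of all operators on the spins in $X$, and (A3) holds with $\theta=1$. The nearest-neighbour interaction $\sum\tau_x\tau_y$ gives the Ising model in a random transverse field.

**Example 2 (fermions).** Order $\mathbb Z^d$ and put $\gamma_x=\tau_x\prod_{y<x}\sigma_y$. Let $\mathcal G_X$ be generated by $\sigma_x$ and $\gamma_x\gamma_y$, $x,y\in X$. Then $\mathcal A_X$ is the even fermionic algebra of $X$. Condition (A3) holds with $\theta(B)=\prod_{x\in B}(-1)^{\#\{y\in F:\,y<x\}}$.

**Example 3 (toric code on the plane).** Label the vertex $(i,j)$ of the square lattice by the site $(i,2j)$, and the plaquette with lower left corner $(i,j)$ by $(i,2j+1)$. The edge from $(i,j)$ to $(i+1,j)$ receives the label $x=(i,2j)$ and the operators
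$$
\mathsf Z=\tau_x\tau_{x+e_1},\qquad \mathsf X=\tau_{x-e_2}\tau_{x+e_2}\prod_{k\ge1}\sigma_{x+ke_1}.
$$
The edge from $(i,j)$ to $(i,j+1)$ receives the label $x=(i,2j+1)$ and the operators
$$
\mathsf X=\tau_{x-e_1}\tau_x,\qquad \mathsf Z=\tau_{x-e_2}\tau_{x+e_2}\prod_{k\ge1}\sigma_{x-ke_1}.
$$
These self-adjoint unitaries anticommute on the same edge and commute on different edges. The product of the four $\mathsf X$ at a vertex, or of the four $\mathsf Z$ around a plaquette, is the corresponding $\sigma_x$. Hence $\sum\omega_xn_x$ is Kitaev's Hamiltonian with random couplings, and $\mathcal H$ is the sum of its four charge sectors.

Let $\mathcal G_X$ be generated by the $\sigma_x$, $x\in X$, and by the edge operators whose label and two flipped sites lie in $X$. Then (A1) and (A2) hold. In (A3), the particles of $F$ multiply each string-carrying generator by a sign $c(x_2)$ that depends only on its row. Choose signs $t(j)$ with $t(j-1)t(j+1)=c(j)$, and take $\theta(B)=\prod_{y\in B}t(y_2)$. Every uniformly bounded finite-range perturbation of the code satisfies (D) after rescaling.

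**1D. Main result.** For a box $\Lambda$, consider
$$
H^\Lambda=\sum_{x\in\Lambda}\omega_xn_x+\epsilon\sum_{X\subset\Lambda}\Phi_X\quad\text{on }\mathcal H_\Lambda .
$$
For small $\epsilon$ it has a simple lowest eigenvalue $E^\Lambda$, with normalized eigenvector $\Omega^\Lambda$. These ground states converge as $\Lambda\uparrow\mathbb Z^d$. Let $\Omega$ be the cyclic vector in the GNS representation of the limit. The infinite-volume Hamiltonian $H\ge0$ is defined there by
$$
\langle O\Omega,e^{-itH}O'\Omega\rangle=\lim_\Lambda\,\langle O\Omega^\Lambda,e^{-it(H^\Lambda-E^\Lambda)}O'\Omega^\Lambda\rangle \tag{1.2}
$$
for local observables $O,O'$. These facts are verified in the course of the proof.

**Theorem 1.1.** *Assume (A1)–(A3), (D) and (E). For every $E_*>0$ there are $\epsilon_*,\mu,\zeta>0$, depending only on $d,r_0,p,E_*$, such that the following holds for $|\epsilon|\le\epsilon_*$.*

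*(A) With probability one, the spectrum of $H$ in $[0,E_*]$ is pure point. Every normalized eigenvector $\Psi$ with eigenvalue in this interval satisfies*
$$
\big|\langle\Psi,O'\Psi\rangle-\langle\Omega,O'\Omega\rangle\big|\le C(\omega,\Psi,|Y|)\,e^{-\mu\operatorname{dist}(0,Y)}
$$
*for all boxes $Y$ and all $O'\in\mathcal A_Y$ with $|O'|_Y\le1$.*

*(B) Let $X,Y\subset\Lambda$ be boxes, and let $O\in\mathcal A_X$, $O'\in\mathcal A_Y$ satisfy $|O|_X,|O'|_Y\le1$. Put $\Psi_f=f(H^\Lambda-E^\Lambda)O\Omega^\Lambda$. Then, uniformly in $\Lambda$,*
$$
\mathbb E\sup_{|f|\le\mathbf 1_{[0,E_*]}}\Big|\langle\Psi_f,O'\Psi_f\rangle-\|\Psi_f\|^2\langle\Omega^\Lambda,O'\Omega^\Lambda\rangle\Big|\le C(|X|,|Y|)\,e^{-\operatorname{dist}(X,Y)^\zeta}.
$$

Take $f(E)=e^{-itE}\mathbf 1_{[0,E_*]}(E)$ in (B). Then, far from $X$, the low-energy part of an excitation created in $X$ looks like the ground state at all times.

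**Remark.** The interval may contain many bands. For $\omega_x$ uniform on $[1,2]$, the unperturbed $n$-particle bands $[n,2n]$ cover $[1,\infty)$. No gap then separates different particle numbers, and the splitting of a particle is a resonant process.

**Remark.** The threshold $\epsilon_*$ depends on $E_*$, and the gap is essential to the proof. We make no claim about positive energy density. The theorem does not contain the XXZ results quoted above, where bounded energy allows arbitrarily many particles.

The proof starts by removing the terms that act on the vacuum. Let $\partial$ denote the derivative along the common shift $\omega_x\mapsto\omega_x+t$ of all the variables.

**Proposition 1.2.** *There is $C_0=C_0(d,r_0)$ such that the following holds for all $\omega\in[1,\infty)^{\mathbb Z^d}$, provided $\eta:=C_0|\epsilon|\le1/4$.*

*(a) For each connected $X$ there is a self-adjoint $W_X\in\mathcal A_X$ that depends only on $\omega|_X$ and is continuous together with $\partial W_X$. These operators satisfy $W_X\delta_\emptyset=0$ and*
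$$
\sup_x\sum_{X:\,x\in\widehat X}e^{2|X|}\big(\|W_X\|+\|\partial W_X\|\big)\le\eta. \tag{1.3}
$$

*(b) For each box $\Lambda$ there are a unitary $U^\Lambda\in\mathcal A_\Lambda$ and a real number $E^\Lambda$ with*
$$
U^\Lambda(H^\Lambda-E^\Lambda)U^{\Lambda*}=K^\Lambda:=\sum_{x\in\Lambda}\omega_xn_x+W^\Lambda,\qquad W^\Lambda=\sum_{X\subset\Lambda}W_X.
$$

*(c) Let $X$ be a box and $O\in\mathcal A_X$. There are $O_Z\in\mathcal A_Z$, indexed by connected $Z\supset X$, such that for every box $\Lambda\supset X$,*
$$
U^\Lambda OU^{\Lambda*}=\sum_{Z\subset\Lambda}O_Z,\qquad \sum_Ze^{|Z|}\|O_Z\|\le2e^{4|X|}|O|_X.
$$
*The map $\pi(O)=\sum_ZO_Z$ extends to an automorphism of $\mathcal A$.*

Transformations of this kind are well known [BHM10, FP20]. We need the exact locality in $\omega$ and the bound on $\partial W_X$, so we give a proof in Section 8.

From now on $\eta\le1/4$, $E_*$ is a positive integer, and $N=4E_*$. A configuration is *light* if $1\le|B|\le N$ and *heavy* if $|B|>N$. The projection onto light configurations is $P$. A finite set $\Lambda$ contains at most $|\Lambda|^N$ light configurations. Constants $C,c$ may depend on $d,r_0,p,E_*$, but not on $\epsilon$.

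## 2. Weighted resolvent bounds

### 2.1. Exponential weights and heavy configurations

Let $Q_X$ be the projection onto configurations that meet $\widehat X$. By (A3), self-adjointness and $W_X\delta_\emptyset=0$, we have $W_X=Q_XW_XQ_X$. The same holds for $\partial W_X$.

An *$X$-block* is a maximal family of configurations that meet $\widehat X$ and agree outside $\widehat X$. The operator $W_X$ acts within $X$-blocks, and each block has $\rho$-diameter less than $|X|$. Hence, for every real $1$-Lipschitz $\phi$,
$$
\|e^\phi W_Xe^{-\phi}\|\le e^{|X|}\|W_X\|. \tag{2.1}
$$
Since $Q_X\le\sum_{x\in\widehat X}n_x$, the Cauchy–Schwarz inequality and (1.3) give
$$
|\langle u,e^\phi W^\Lambda e^{-\phi}v\rangle|\le\eta\,\|\mathcal N^{1/2}u\|\,\|\mathcal N^{1/2}v\|. \tag{2.2}
$$
The same bound holds for $\partial W^\Lambda$. Thus, on $\mathcal H_\Lambda$,
$$
K^\Lambda\ge\tfrac34\mathcal N,\qquad\partial K^\Lambda\ge\tfrac34\mathcal N. \tag{2.3}
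$$
In particular $E^\Lambda$ is the simple lowest eigenvalue of $H^\Lambda$, and $\Omega^\Lambda=U^{\Lambda*}\delta_\emptyset$.

For bounded $\phi$, (2.2) also holds with $\Lambda=\mathbb Z^d$. So $K=K^{\mathbb Z^d}$ is defined as a form sum on the domain of $\mathcal N^{1/2}$. Finitely supported vectors $u$ lie in its operator domain, because $\sum_X\|W_Xu\|<\infty$.

**Definition 2.1.** For a box $\Lambda$, let $\Sigma(\Lambda)$ be the spectrum of $K^\Lambda$ on $\mathcal H'_\Lambda$, and $G^\Lambda(E)$ its resolvent there. For $0\le m\le1$ put
$$
\mathcal R_m(\Lambda,E)=\sup\big\{\|e^\phi G^\Lambda(E)e^{-\phi}\|:\ \phi\text{ real and $m$-Lipschitz}\big\},
$$
with $\mathcal R_m=\infty$ if $E\in\Sigma(\Lambda)$. This quantity is nondecreasing in $m$.

The first lemma is a Combes–Thomas bound [CT73]. It controls all heavy configurations at once, although there are exponentially many of them.

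**Lemma 2.1.** *Let $E\le E_*$, $u\in\mathcal H'_\Lambda$ and $f=(K^\Lambda-E)u$. For $1$-Lipschitz $\phi$,*
$$
\|e^\phi u\|\le2\|e^\phi f\|+2\|e^\phi Pu\|. \tag{2.4}
$$
*This also holds for $\Lambda=\mathbb Z^d$ if $\phi$ is bounded and $u\in D(K)$. For a box $\Lambda$ and $E\le0$, we have $\mathcal R_1(\Lambda,E)\le2$.*

*Proof.* Put $v=(1-P)e^\phi u$ and $v'=Pe^\phi u$. On heavy configurations $E\le\mathcal N/4$. So (2.2) gives
$$
\operatorname{Re}\langle v,e^\phi f\rangle\ge\tfrac12\|\mathcal N^{1/2}v\|^2-\tfrac14\sqrt N\,\|\mathcal N^{1/2}v\|\,\|v'\|.
$$
Therefore $\sqrt N\|v\|\le\|\mathcal N^{1/2}v\|\le2\|e^\phi f\|+\frac12\sqrt N\|v'\|$, which implies (2.4). If $E\le0$, then (2.2) gives $\operatorname{Re}\langle e^\phi u,e^\phi f\rangle\ge\frac34\|e^\phi u\|^2$. ∎

### 2.2. A Wegner-type bound

The operator $K^\Lambda$ need not be monotone in each $\omega_x$. Monotonicity under the common shift suffices, as in Wegner's argument [W81].

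**Lemma 2.2.** *The set $\Sigma(\Lambda)$ lies in $[3/4,\infty)$ and has at most $|\Lambda|^N$ points in $[0,2E_*]$. For every interval $J\subset(-\infty,2E_*]$,*
$$
\mathbb P\{\Sigma(\Lambda)\cap J\ne\emptyset\}\le C|\Lambda|^{N+1}|J|.
$$

*Proof.* By (2.3) and the min-max principle, only the first $|\Lambda|^N$ eigenvalues $\lambda_k$ can be at most $2E_*$. Let $J=[a,b]$ with $a<b$, and let $\omega'$ be $\omega$ shifted by $t=2(b-a)$. By (2.3), $\lambda_k(\omega)\ge a$ implies $\lambda_k(\omega')>b$. Hence
$$
\mathbb P\{\lambda_k\in J\}\le\mathbb P\{\lambda_k(\omega')>b\}-\mathbb P\{\lambda_k(\omega)>b\}\le|\Lambda|\,\|p(\cdot-t)-p\|_{L^1}\le C|\Lambda|t.
$$
Now sum over $k$. ∎

### 2.3. Radial descent in Fock space

**Definition 2.2.** Let $\mathcal S$ be a family of nonempty configurations in a box $\Lambda$. We say that $K^\Lambda-E$ is *$(m,\Theta)$-subharmonic off $\mathcal S$* if
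$$
\|e^\phi u\|\le\Theta\big(\|e^\phi(K^\Lambda-E)u\|+\|e^\phi\mathbf 1_{\mathcal S}u\|\big) \tag{2.5}
$$
for all $u\in\mathcal H'_\Lambda$ and all $m$-Lipschitz $\phi$.

The next lemma is an operator form of the Radial Descent Lemma of [C08, BCSS09]. As there, the loss is governed by the total width of the singular annuli.

**Lemma 2.3.** *Let $0\le m\le1$, and let $K^\Lambda-E$ be $(m,\Theta)$-subharmonic off $\mathcal S$. Suppose that $\mathcal S$ is a union of at most $k$ sets of $\rho$-diameter at most $D$, and that $\Theta\ge\max\{2,k,|\Lambda|,\|G^\Lambda(E)\|\}$. Then*
$$
\mathcal R_m(\Lambda,E)\le4\Theta^3\exp\big(2k(D+10\log\Theta)\big).
$$

*Proof.* Let $\phi$ be $m$-Lipschitz and $w=5\log\Theta$. Cover $\phi(\mathcal S)$ by $k$ closed intervals of length $D$, and enlarge each by $w$ on both sides. The union has at most $k$ components $[a_i-w,b_i+w]$, of total length at most $k(D+2w)$. Moreover $\phi(\mathcal S)\subset\bigcup_i[a_i,b_i]$.

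Let $g$ be continuous, with slope $-1$ on each $[a_i-w,a_i]$, slope $0$ on each $[a_i,b_i]$, and slope $1$ elsewhere. Normalize it by $g(r)=r$ near $-\infty$. Then $\psi=g\circ\phi$ is $m$-Lipschitz and
$$
0\le\phi-\psi\le2k(D+2w). \tag{2.6}
$$
Put $g_i=g(a_i)$, and let $\chi_i$ be the indicator of $\{a_i-w\le\phi\le b_i+w\}$. On this set $\psi\ge g_i$.

The commutator $[W_X,\chi_i]$ vanishes on every $X$-block on which $\chi_i$ is constant. On any other $X$-block, $\phi$ stays within $|X|$ of $a_i-w$ or of $b_i+w$. Hence $\psi\ge g_i+w-|X|$ there. By (1.3),
$$
e^{g_i}\|[K^\Lambda,\chi_i]u\|\le2\eta|\Lambda|e^{-w}\|e^\psi u\|\le\Theta e^{-w}\|e^\psi u\|.
$$
With $f=(K^\Lambda-E)u$, we have $\chi_iu=G^\Lambda(E)\big(\chi_if+[K^\Lambda,\chi_i]u\big)$. Consequently
$$
\|e^\psi\mathbf 1_{\mathcal S}u\|\le\sum_ie^{g_i}\|\chi_iu\|\le\Theta^2\|e^\psi f\|+\Theta^3e^{-w}\|e^\psi u\|.
$$
Insert this into (2.5) for the weight $\psi$. Since $\Theta^4e^{-w}\le1/2$, we obtain $\|e^\psi u\|\le4\Theta^3\|e^\psi f\|$. Now use (2.6). ∎

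## 3. Decoupling of clusters in configuration boxes

Let $\Lambda$ be a box or all of $\mathbb Z^d$. Let $A\subset\Lambda$ be light and $L\ge1$ an integer. Start with the cubes of radius $L$ around the points of $A$. Whenever two of the current boxes intersect, replace them by the smallest box containing both, following some fixed order. Finally, intersect the resulting boxes with $\Lambda$.

This gives disjoint boxes $\Lambda_1,\dots,\Lambda_q$, with $q\le N$. Each meets $A$ and has diameter at most $2NL$. For each $x\in A$, one of them contains all points of $\Lambda$ within distance $L$ of $x$. Define
$$
\mathbf B_L(A)=\Big\{B\subset\bigcup_i\Lambda_i:\ B\cap\Lambda_i\ne\emptyset\text{ for all }i\Big\},\qquad K^{A,L}=\sum_iK^{\Lambda_i}\ \text{ on }\ell^2(\mathbf B_L(A)).
$$
The dependence on $\Lambda$ is suppressed. We call $\mathbf B_L(A)$ *interactive* if $q=1$ and *non-interactive* otherwise. On it, $\rho_A\le2NL$.

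The operators $K^{\Lambda_i}$ commute by (A1), and they depend on disjoint sets of random variables. They preserve $\ell^2(\mathbf B_L(A))$ because $W_X=Q_XW_X$. By (A3), each $K^{\Lambda_i}$ acts there, up to diagonal phases, as a direct sum of copies of its restriction to $\mathcal H'_{\Lambda_i}$. In particular,
$$
\operatorname{spec}K^{A,L}\subset\Sigma(\Lambda_1)+\dots+\Sigma(\Lambda_q). \tag{3.1}
$$

Put
$$
u_A(E)=(K^{A,L}-E)^{-1}\delta_A,\qquad M_m(A,L,E)=\|e^{m\rho_A}u_A(E)\|,
$$
with $M_m=\infty$ on the spectrum of $K^{A,L}$.

**Definition 3.1.** The box $\mathbf B_L(A)$ is *$(E,m)$-non-singular* if $M_m(A,L,E)\le Ne^{\sqrt L}$, and *$(E,m)$-singular* otherwise.

**Lemma 3.1 (geometric resolvent inequality).** *Let $0\le m'<m\le1$, and suppose $M_m(A,L,E)<\infty$. If $u\in\mathcal H'_\Lambda\cap D(K^\Lambda)$, $f=(K^\Lambda-E)u$ and $\phi$ is $m'$-Lipschitz, then*
$$
e^{\phi(A)}|u(A)|\le M_m(A,L,E)\Big(\|e^\phi f\|+CL^de^{-(m-m')L}\|e^\phi u\|\Big). \tag{3.2}
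$$

*Proof.* We have $(K^\Lambda-E)u_A=\delta_A+r_A$, where $r_A=\sum W_Xu_A$. The sum runs over those $X\subset\Lambda$ that lie in no $\Lambda_i$ and for which $\widehat X$ meets $\bigcup_i\Lambda_i$.

Such an $X$ is not contained in the cube of radius $L$ around any point of $A$. Hence every $B$ meeting $\widehat X$ has $\rho_A(B)\ge L-|X|$. By (2.1),
$$
\|e^{m'\rho_A}W_Xu_A\|\le e^{|X|}\|W_X\|\,\|e^{m'\rho_A}Q_Xu_A\|\le e^{2|X|}\|W_X\|\,e^{-(m-m')L}M_m.
$$
Summing with (1.3) gives $\|e^{m'\rho_A}r_A\|\le CL^de^{-(m-m')L}M_m$. It remains to use $u(A)=\langle u_A,f\rangle-\langle r_A,u\rangle$ and $\phi(A)-\phi\le m'\rho_A$. ∎

The next lemma plays the role of the NITRoNS principle of [BCSS09]. Write $\Sigma_i^c=\sum_{j\ne i}\Sigma(\Lambda_j)$, with $\Sigma^c_1=\{0\}$ if $q=1$.

**Lemma 3.2.** *For $0\le m\le1$,*
$$
M_m(A,L,E)\le\sum_{i=1}^q\ \max_{\nu\in\Sigma_i^c}\mathcal R_m(\Lambda_i,E-\nu).
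$$

*Proof.* By (3.1), we may assume $E\notin\operatorname{spec}K^{A,L}$. Put $\phi_i(B)=m\rho(A\cap\Lambda_i,B\cap\Lambda_i)$. Then $e^{m\rho_A}\le\sum_ie^{\phi_i}$ on $\mathbf B_L(A)$, and $\phi_i(A)=0$.

The operator $\sum_{j\ne i}K^{\Lambda_j}$ commutes with both $K^{\Lambda_i}$ and $\phi_i$. On its eigenspace with eigenvalue $\nu\in\Sigma_i^c$,
$$
e^{\phi_i}(K^{A,L}-E)^{-1}e^{-\phi_i}=e^{\phi_i}(K^{\Lambda_i}+\nu-E)^{-1}e^{-\phi_i}.
$$
The right side has norm at most $\mathcal R_m(\Lambda_i,E-\nu)$, and the eigenspaces are orthogonal. ∎

## 4. From localization to a bound for pairs of boxes

Call $\mathbf B_L(A)$ *$E$-good* if $M_{1/2}(A,L,E)\le e^{L/10}$.

**Theorem 4.1.** *Suppose there are $\zeta\in(0,1/2)$ and $L_*$ such that*
$$
\mathbb P\big\{\exists E\in[0,E_*]:\ \text{neither }\mathbf B_L(A)\text{ nor }\mathbf B_L(B)\text{ is $E$-good}\big\}\le e^{-L^{2\zeta}} \tag{4.1}
$$
*whenever $\Lambda$ is a box or $\mathbb Z^d$, $L\ge L_*$, and $A,B\subset\Lambda$ are light with $\rho(A,B)>4NL$. Put $\mu=1/(50N)$. Then:*

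*(i) Uniformly in boxes $\Lambda$ and points $x$, with the norm taken on $\mathcal H_\Lambda$,*
$$
\mathbb E\sup_{|f|\le\mathbf 1_{[0,E_*]}}\big\|e^{\rho_x^\zeta}f(K^\Lambda)e^{-\rho_x}\big\|\le C.
$$

*(ii) Almost surely, $K$ has pure point spectrum in $[0,E_*]$, and all corresponding eigenvectors satisfy $\|e^{\mu\rho_0}\psi\|<\infty$.*

*(iii) Assertions (A) and (B) of Theorem 1.1 hold.*

The proof is in Section 9. For the toric code, (i) and (ii) cover all four charge sectors, including those that contain a single anyon.

We derive (4.1) from a fixed-energy MSA in the tradition of [FS83, DK89]. For $j=0,1,\dots,2E_*$, consider the following statement.

**(S$_j$)** *There are $m\in(1/2,1]$, $\beta\in(0,1)$, $L_*$ and $\epsilon_*>0$ such that*
$$
\mathbb P\big\{\mathcal R_m(\Lambda,E)>e^{\sqrt L}\big\}\le e^{-L^\beta}
$$
*for $|\epsilon|\le\epsilon_*$, $E\le j/2$, $L\ge L_*$ and all boxes $\Lambda$ of diameter at most $2NL$.*

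Statement (S$_0$) holds by Lemma 2.1. To pass from (S$_j$) to (S$_{j+1}$) we use a second induction, on the scale. It starts with the following lemma.

**Lemma 4.2.** *For every sufficiently large $\ell$ there is $\epsilon(\ell)>0$ such that*
$$
\mathbb P\big\{\mathcal R_m(\Lambda,E)>e^{\sqrt\ell}\big\}\le\ell^{-50d-1}\quad\text{for all boxes $\Lambda$ of diameter at most }2N\ell, \tag{4.2}
$$
*whenever $|\epsilon|\le\epsilon(\ell)$, $E\le E_*$ and $m\le1$.*

*Proof.* Write $\omega(B)=\sum_{x\in B}\omega_x$. The density $p$ is bounded. So, outside an event of probability $C|\Lambda|^Ne^{-\sqrt\ell}$, every light $B\subset\Lambda$ satisfies $|\omega(B)-E|\ge2e^{-\sqrt\ell}$. Heavy configurations always satisfy this bound.

For small $\epsilon$, (2.2) gives $\|e^\phi W^\Lambda e^{-\phi}\|\le\eta|\Lambda|\le e^{-\sqrt\ell}$ on $\mathcal H'_\Lambda$. A Neumann series then yields $\mathcal R_1(\Lambda,E)\le e^{\sqrt\ell}$. ∎

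## 5. Non-interactive boxes

**Lemma 5.1.** *Assume (S$_j$) for some $j<2E_*$, with constants $m,\beta,\epsilon_*$. Let $E\le(j+1)/2$ and $|\epsilon|\le\epsilon_*$, and let $L$ be sufficiently large. Then every non-interactive box satisfies*
$$
\mathbb P\{\mathbf B_L(A)\text{ is $(E,m)$-singular}\}\le e^{-L^\beta/2}.
$$

*Proof.* If the box is singular, Lemma 3.2 gives $i$ and $\nu\in\Sigma_i^c$ with $\mathcal R_m(\Lambda_i,E-\nu)>e^{\sqrt L}$. By Lemma 2.1, $\nu<E$. By Lemma 2.2, $\Sigma_i^c$ has at most $L^C$ such points. Since $q\ge2$, all of them are at least $3/4$, so $E-\nu\le j/2$.

The set $\Sigma_i^c$ is independent of $\omega|_{\Lambda_i}$. Condition on it and apply (S$_j$). The probability of singularity is at most $NL^Ce^{-L^\beta}$. ∎

## 6. Interactive boxes

Fix $j<2E_*$. Assume (S$_j$) with constants $m_0,\beta,\epsilon_*$, and let $|\epsilon|\le\epsilon_*$. As in [GK01], we allow the number of singular sub-boxes to grow with the scale.

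**Lemma 6.1.** *There is $\ell_*$, independent of $\epsilon$, with the following property. Let $E\le(j+1)/2$, $1/2<m\le m_0$ and $\ell\ge\ell_*$, and assume (4.2). Put $m'=m-\ell^{-1/4}$. Then*
$$
\mathbb P\big\{\mathcal R_{m'}(\Lambda,E)>e^{\sqrt L}\big\}\le e^{-L^{\beta/26}}
$$
*for $\ell^5\le L\le\ell^{25}$ and every box $\Lambda$ of diameter at most $2NL$.*

*Proof.* We have $|\Lambda|\le C\ell^{25d}$. Call a box $\Lambda'\subset\Lambda$ *irregular* if its diameter is at most $2N\ell$ and $\mathcal R_m(\Lambda',E)>e^{\sqrt\ell}$. Consider the events
$$
\begin{aligned}
\mathbf T&=\{\text{some non-interactive }\mathbf B_\ell(A),\ A\subset\Lambda,\text{ is $(E,m)$-singular}\},\\
\mathbf S&=\{\Lambda\text{ contains $\ell$ pairwise disjoint irregular boxes}\},\\
\mathbf R&=\{\operatorname{dist}(E,\Sigma(\Lambda))<e^{-\ell}\}.
\end{aligned}
$$
Lemmas 5.1 and 2.2 give
$$
\mathbb P(\mathbf T)\le|\Lambda|^Ne^{-\ell^\beta/2},\qquad\mathbb P(\mathbf R)\le C|\Lambda|^{N+1}e^{-\ell}.
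$$
There are at most $|\Lambda|^2$ sub-boxes, and disjoint ones are independent. Hence
$$
\mathbb P(\mathbf S)\le\big(|\Lambda|^2\ell^{-50d-1}\big)^\ell\le e^{-\ell}.
$$
For large $\ell$, the three bounds add up to less than $e^{-L^{\beta/26}}$.

Suppose that none of these events occurs. Let $\mathcal S$ be the family of light $A\subset\Lambda$ for which $\mathbf B_\ell(A)$ is $(E,m)$-singular. Every such box is interactive. By Lemma 3.2, each $A\in\mathcal S$ lies in an irregular box.

A maximal disjoint family of irregular boxes has fewer than $\ell$ members, and every irregular box meets one of them. Thus $\mathcal S$ is a union of at most $\ell$ sets of $\rho$-diameter at most $6N\ell$.

Let $\phi$ be $m'$-Lipschitz, $u\in\mathcal H'_\Lambda$ and $f=(K^\Lambda-E)u$. Summing (3.2) over the light $A\notin\mathcal S$ gives
$$
\|e^\phi Pu\|\le\|e^\phi\mathbf 1_{\mathcal S}u\|+N|\Lambda|^Ne^{\sqrt\ell}\Big(\|e^\phi f\|+C\ell^de^{-\ell^{3/4}}\|e^\phi u\|\Big).
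$$
Insert this into (2.4) and absorb the last term. It follows that $K^\Lambda-E$ is $(m',e^\ell)$-subharmonic off $\mathcal S$. Lemma 2.3 now gives
$$
\mathcal R_{m'}(\Lambda,E)\le e^{C\ell^2}\le e^{\ell^{5/2}}\le e^{\sqrt L}.\qquad∎
$$

*Proof of (S$_{j+1}$).* Choose $\ell_0\ge\ell_*$ and put $\ell_{k+1}=\ell_k^5$. Take $\ell_0$ so large that Lemma 4.2 applies, that $m_0-\sum_k\ell_k^{-1/4}>1/2$, and that $e^{-L^{\beta/26}}\le L^{-50d-1}$ for $L\ge\ell_0$. Then decrease $\epsilon_*$ so that (4.2) holds at scale $\ell_0$.

Lemma 6.1 carries (4.2) from each $\ell_k$ to $\ell_{k+1}$, with the stated loss in $m$. The intervals $[\ell_k^5,\ell_k^{25}]$ cover $[\ell_1,\infty)$. This proves (S$_{j+1}$) with exponent $\beta/26$. ∎

After $2E_*$ steps we reach the energy $E_*$. Use (S$_{2E_*}$) for interactive boxes and Lemma 5.1 for the others. This gives $\beta\in(0,1)$ and $\epsilon_*>0$ such that
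$$
\mathbb P\{\mathbf B_L(A)\text{ is $(E,\tfrac12)$-singular}\}\le e^{-L^\beta} \tag{6.1}
$$
for $|\epsilon|\le\epsilon_*$, all $E\le E_*$, all light $A$ and all large $L$, uniformly in $\Lambda$.

## 7. Pairs of distant boxes

We now pass from one energy to all energies. Arguments of this type appear in [ETV11]. Here polynomial interpolation preserves the exponential weight. Let $L$ be large and $h=e^{-L^\beta/2}$.

**Lemma 7.1.** *With probability at least $1-Ch$, the box $\mathbf B_L(A)$ is $E$-good for every $E\in[0,E_*]$ with $\operatorname{dist}(E,\operatorname{spec}K^{A,L})\ge\sqrt h$.*

*Proof.* By (6.1), with the stated probability the box is $(E',\frac12)$-non-singular for every $E'\in h\mathbb Z\cap[-1,E_*]$.

Let $k=\lfloor L/10\rfloor$, and let $E_1>\dots>E_k$ be the $k$ largest grid points not exceeding $E$. Then $0\le E-E_j\le jh$. Hence the Lagrange polynomials of these nodes satisfy $|l_j(E)|\le\binom kj$. We use the identity
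$$
\frac1{\lambda-E}=\sum_{j=1}^k\frac{l_j(E)}{\lambda-E_j}+\frac1{\lambda-E}\prod_{j=1}^k\frac{E-E_j}{\lambda-E_j}.
$$
For $\lambda\in\operatorname{spec}K^{A,L}$, the last term has modulus at most $h^{-1/2}(2k\sqrt h)^k\le e^{-NL}$. Since $\rho_A\le2NL$ on the box,
$$
M_{1/2}(A,L,E)\le2^kNe^{\sqrt L}+1\le e^{L/10}.\qquad∎
$$

*Proof of (4.1).* Let $\rho(A,B)>4NL$. After exchanging $A$ and $B$ if necessary, some $x\in A$ has $\operatorname{dist}(x,B)>4NL$. Let $\Lambda_1$ be the box in the construction of $\mathbf B_L(A)$ that contains $x$. It is disjoint from all the boxes $\Lambda_i'$ used to construct $\mathbf B_L(B)$.

Exclude the two exceptional events of Lemma 7.1, and suppose that neither box is $E$-good. By (3.1), there are
$$
\lambda\in\Sigma(\Lambda_1),\qquad\nu\in\Sigma_1^c,\qquad\nu'\in\sum_i\Sigma(\Lambda'_i),
$$
all at most $2E_*$, such that $|\lambda+\nu-\nu'|\le2\sqrt h$.

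There are at most $L^C$ possible pairs $(\nu,\nu')$, and they are independent of $\omega|_{\Lambda_1}$. By Lemma 2.2, the left side of (4.1) is at most $Ch+L^C\sqrt h$. Thus (4.1) holds with $\zeta=\beta/4$. ∎

Theorem 1.1 now follows from Proposition 1.2 and Theorem 4.1, which are proved below.

## 8. Appendix A. Proof of Proposition 1.2

In this section, constants depend only on $d$ and $r_0$.

### 8.1. Norms on interactions

An *interaction* is a family $V=(V_X)$ indexed by connected sets, where $V_X\in\mathcal A_X$ depends only on $\omega|_X$ and is continuous together with $\partial V_X$. Put $V^\Lambda=\sum_{X\subset\Lambda}V_X$ and $|V_X|=|V_X|_X+|\partial V_X|_X$. Define
$$
\|V\|_\kappa=\sup_{\omega,z}\sum_{X\ni z}e^{\kappa|X|}|V_X|,\qquad\|V\|^*_\kappa=\sup_{\omega,z}\sum_{X\ni z}|X|^{d+1}e^{\kappa|X|}|V_X|.
$$
If $x\in\widehat X$ and $z\in X$, then $|X|\ge1+|x-z|$. Summing over $z$ gives
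$$
\sum_{X:\,x\in\widehat X}e^{\kappa|X|}|V_X|\le C\|V\|_\kappa^*. \tag{8.1}
$$

Define $\operatorname{ad}_SV=[S,V]$ by
$$
[S,V]_Z=\sum_{X\cup Y=Z,\ X\cap Y\ne\emptyset}[S_X,V_Y].
$$
By (A1), $[S,V]^\Lambda=[S^\Lambda,V^\Lambda]$.

Let $0<\delta<\kappa$. Separate the cases $z\in X$ and $z\in Y$, and use $|X|e^{-\delta|X|}\le1/(e\delta)$. This gives $\|[S,V]\|_{\kappa-\delta}\le\frac4{e\delta}\|S\|_\kappa\|V\|_\kappa$. Applying this $k$ times with $\delta/k$, we obtain the standard bound (cf. [ADHH17])
$$
\|\operatorname{ad}_S^kV\|_{\kappa-\delta}\le k!\,\big(4\|S\|_\kappa/\delta\big)^k\|V\|_\kappa. \tag{8.2}
$$

The action of $V$ on the vacuum is described by $v_{X,B}=\langle\delta_B,V_X\delta_\emptyset\rangle$, $\emptyset\ne B\subset X$. Set
$$
\bar v_{X,B}=|v_{X,B}|+|\partial v_{X,B}|,\qquad \bar v_X=\sum_B\bar v_{X,B},\qquad b_\kappa(V)=\sup_{\omega,z}\sum_{X\ni z}e^{\kappa|X|}\bar v_X.
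$$
Then $b_\kappa$ is a seminorm, and $b_\kappa(V)\le\|V\|_\kappa$.

### 8.2. One step

Let $V$ have self-adjoint terms. Assume $\kappa\ge3$, $\|V\|^*_\kappa\le1$, $0<\delta\le1$ and $b:=b_\kappa(V)\le\delta/32$. Write $H_0=\sum_x\omega_xn_x$, and $H_0^\Lambda$ for its part in $\Lambda$.

The coefficient $v_{X,B}$ vanishes unless $B=s(g)$ for some $g\in\mathcal G_X$. For each such $B\neq\emptyset$, fix one $g$ and put $a_{X,B}=cg\prod_{x\in B}(1-n_x)$. The phase $c$ is chosen so that $a_{X,B}\delta_\emptyset=\delta_B$. Then
$$
|a_{X,B}|_X\le1,\qquad a_{X,B}^*\delta_\emptyset=0,\qquad[H_0,a_{X,B}]=\omega(B)a_{X,B}.
$$
Put $s_{X,B}=v_{X,B}/\omega(B)$, and define
$$
S_X=\sum_B\big(s_{X,B}a_{X,B}-\text{h.c.}\big),\qquad T_X=\sum_B\big(v_{X,B}a_{X,B}+\text{h.c.}\big).
$$
Since $\omega(B)\ge|B|$ and $\partial\omega(B)=|B|$,
$$
|s_{X,B}|+|\partial s_{X,B}|\le2\bar v_{X,B}/|B|. \tag{8.3}
$$
Hence $\|S\|_\kappa\le4b$ and $\|T\|_\kappa\le2b$. Moreover $[S_X,H_0]=-T_X$ and $b_\kappa(V-T)=0$.

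It follows that $e^{S^\Lambda}(H_0^\Lambda+V^\Lambda)e^{-S^\Lambda}=H_0^\Lambda+V'^\Lambda$, where
$$
V'=V-T+[S,V]+R,\qquad R=\sum_{k\ge2}\frac1{k!}\big(\operatorname{ad}_S^kV-\operatorname{ad}_S^{k-1}T\big).
$$
The terms of $V'$ are self-adjoint. By (8.2),
$$
\|R\|_{\kappa-\delta}\le Cb^2\delta^{-2},\qquad\|V'-V\|^*_{\kappa-2\delta}\le Cb\,\delta^{-d-2}. \tag{8.4}
$$
We claim that
$$
b_{\kappa-\delta}(V')\le C\|V\|_\kappa^*\,b+Cb^2\delta^{-2}. \tag{8.5}
$$

Only $[S,V]$ needs to be estimated. Put $V_Y^\circ=V_Y-\langle\delta_\emptyset,V_Y\delta_\emptyset\rangle$. Then
$$
[S_X,V_Y]\delta_\emptyset=S_XV_Y^\circ\delta_\emptyset-\sum_Bs_{X,B}V_Y^\circ\delta_B.
$$
Measure each vector by its $\ell^1$ norm plus that of its $\partial$-derivative. The vector $V_Y^\circ\delta_\emptyset$ has size $\bar v_Y$. By (A3), so does $V_Y^\circ\delta_B$ when $B\cap\widehat Y=\emptyset$. For the other $B$, its size is at most $2|V_Y|$. By (8.3), the displayed vector has size at most
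$$
6\,\bar v_X\bar v_Y+4|V_Y|\sum_{B:\,B\cap\widehat Y\ne\emptyset}\frac{\bar v_{X,B}}{|B|}.
$$
Multiply by $e^{(\kappa-\delta)(|X|+|Y|)}$ and sum over intersecting $X,Y$ with $z\in X\cup Y$. The first term contributes at most $Cb^2/\delta$. For the second there are two cases.

- If $z\in X$, sum first over $Y$. By (8.1) this gives $C|B|\,\|V\|_\kappa^*$, and the factor $|B|$ cancels.
- If $z\in Y$, sum first over $X$ and $B$. This gives at most $|Y|\,b$.

In both cases the total is at most $C\|V\|^*_\kappa b$. This proves (8.5).

### 8.3. The iteration

Start with $V^{(0)}=\epsilon\Phi$ and $\kappa_0=4$, and put $\eta_0=\|V^{(0)}\|_4^*\le C|\epsilon|$. Let $\delta_j=1/(4(j+1)^2)$ and $\kappa_{j+1}=\kappa_j-2\delta_j$, so that $\kappa_j>3$ for all $j$. Apply the step repeatedly, with generators $S_j$.

For small $\eta_0$, (8.4) and (8.5) give, by induction,
$$
b_{\kappa_j}(V^{(j)})\le2^{-j}\eta_0,\qquad\|V^{(j)}\|^*_{\kappa_j}\le\eta_0\Big(1+C\sum_{i<j}2^{-i}\delta_i^{-d-2}\Big)\le C'\eta_0.
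$$
Thus $V^{(j)}$ converges in $\|\cdot\|_3^*$ to an interaction $V^{(\infty)}$ with $b_3(V^{(\infty)})=0$. Put $W_X=(V_X^{(\infty)})^\circ$. Then (a) follows from (8.1).

Since $\|S_j\|_{\kappa_j}\le2^{2-j}\eta_0$, the limit $U^\Lambda=\lim_je^{S_j^\Lambda}\cdots e^{S_0^\Lambda}$ exists. It satisfies (b), with $E^\Lambda$ the sum of the subtracted constants.

For (c), regard $O$ as an interaction with the single term $O_X=O$. By (8.2), the interactions $e^{\operatorname{ad}S_j}\cdots e^{\operatorname{ad}S_0}O$ converge in $\|\cdot\|_3$. For small $\eta_0$, their norms are at most
$$
\|O\|_4\prod_i\big(1-4\|S_i\|_{\kappa_i}/\delta_i\big)^{-1}\le2e^{4|X|}|O|_X.
$$
All their terms are indexed by sets containing $X$. This gives the $O_Z$, and shows that $U^\Lambda OU^{\Lambda*}\to\pi(O)$ in norm.

Likewise, the interactions $e^{-\operatorname{ad}S_0}\cdots e^{-\operatorname{ad}S_j}O$ are bounded in $\|\cdot\|_2$ uniformly in $j$. To see this, start from $\kappa=3$ and lose $\delta_i$ at the factor with index $i$. So $U^{\Lambda*}OU^\Lambda$ also converges in norm as $\Lambda\uparrow\mathbb Z^d$. The two limits extend to mutually inverse isometric $*$-homomorphisms of $\mathcal A$. ∎

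## 9. Appendix B. Proof of Theorem 4.1

Let $\Lambda$ be a box or $\mathbb Z^d$, and let $K^\Lambda\psi=E\psi$ with $0<E\le E_*$. Apply (3.2) with $m=1/2$, $m'=1/4$ and $\phi=-\rho_A/4$. For large $L$ this gives
$$
|\psi(A)|\le e^{-L/8}\|e^{-\rho_A/4}\psi\|\quad\text{if $\mathbf B_L(A)$ is $E$-good}. \tag{9.1}
$$
We also use that, for light $A$,
$$
\#\{B\text{ light}:\ \rho(A,B)\le r\}\le\big(N(2r+1)^d\big)^N. \tag{9.2}
$$

*Proof of (i).* Let $\Lambda$ be a box. Take an orthonormal eigenbasis $(\psi_j)$ of the spectral subspace of $K^\Lambda$ for $(0,E_*]$. For light $A,B$ put
$$
\mathcal Q(A,B)=\sum_j|\psi_j(A)\psi_j(B)|\le1.
$$
By (2.4), Bessel's inequality and (9.2),
$$
\sum_j\|e^{-\rho_A/4}\psi_j\|^2\le4\sum_{B\text{ light}}e^{-\rho(A,B)/2}\le C.
$$
Take $L=\lfloor\rho(A,B)/(5N)\rfloor$, and suppose that $L$ is large. Outside the event in (4.1), each $\psi_j$ satisfies (9.1) at $A$ or at $B$. The Cauchy–Schwarz inequality then gives $\mathcal Q(A,B)\le Ce^{-L/8}$. Hence, for all light $A,B$,
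$$
\mathbb E\,\mathcal Q(A,B)\le Ce^{-c\rho(A,B)^{2\zeta}}.
$$
The functions $\rho_x^\zeta$ and $-\rho_x$ are $1$-Lipschitz, since $\rho$ is an integer-valued metric. Apply (2.4) to each $\psi_j$ with these two weights. This gives
$$
\sup_f\big\|e^{\rho_x^\zeta}f(K^\Lambda)e^{-\rho_x}\big\|\le1+4\sum_{A,B\text{ light}}e^{\rho_x(B)^\zeta-\rho_x(A)}\mathcal Q(A,B),
$$
where the term $1$ comes from the vacuum. Now use $\rho_x(B)^\zeta\le\rho_x(A)^\zeta+\rho(A,B)^\zeta$ and (9.2).

*Proof of (ii).* The operators $(H_0+1)^{-1/2}W^\Lambda(H_0+1)^{-1/2}$ have norm at most $1/4$. They converge on each basis vector as $\Lambda\uparrow\mathbb Z^d$, hence strongly. By the Neumann series,
$$
H_0+W^\Lambda\to K\quad\text{in the strong resolvent sense}. \tag{9.3}
$$
On the invariant subspace $\mathcal H_\Lambda$, the left side equals $K^\Lambda$.

Put $f_0(E)=(1-E/E_*)_+$. By (i), (9.3) and Fatou's lemma, almost surely
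$$
\sup_t\big\|e^{\rho_0^\zeta}e^{-itK}f_0(K)\delta_B\big\|<\infty\quad\text{for every configuration }B.
$$
Each set $\{\rho_0\le r\}$ is finite, so these orbits are precompact. By the RAGE theorem, a vector with precompact orbit has no component in the continuous subspace. The vectors $f_0(K)\delta_B$ span a dense subspace of the spectral subspace for $[0,E_*)$. Thus the spectrum in $[0,E_*]$ is pure point.

Next apply the Borel–Cantelli lemma to (4.1), with $L=\lfloor\rho(A,B)/(5N)\rfloor$, using (9.2). Almost surely, for each light $A$, the event in (4.1) occurs for only finitely many light $B$.

Let $\psi$ be an eigenvector with eigenvalue $E\in(0,E_*]$. By (2.4) with $\phi=0$, some light $A$ has $\psi(A)\ne0$. By (9.1), $\mathbf B_L(A)$ is not $E$-good for any large $L$. So $\mathbf B_L(B)$ is $E$-good for all but finitely many light $B$, and (9.1) gives
$$
|\psi(B)|\le C(\omega,\psi)\,e^{-\rho(A,B)/(40N)}\quad\text{for all light }B.
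$$
Hence $\|e^{\mu\rho_0}P\psi\|<\infty$. Apply (2.4) with $\phi=\min(\mu\rho_0,t)$ and let $t\to\infty$. The only eigenvector with eigenvalue $0$ is $\delta_\emptyset$.

*Proof of (iii).* By Proposition 1.2(c), the ground states converge to $O\mapsto\langle\delta_\emptyset,\pi(O)\delta_\emptyset\rangle$. Since $\pi$ is an automorphism, the GNS space is the closure of $\mathcal A\delta_\emptyset$. This space is invariant under $e^{-itK}$, by (9.3) and because $K^\Lambda\in\mathcal A_\Lambda$. Again by (9.3), the limit (1.2) exists, and $H$ is the restriction of $K$ to this space.

Let $O'\in\mathcal A_Y$ with $|O'|_Y\le1$. By (A3), the compression of $O'_Z$ to the range of $1-Q_Z$ is the scalar $\langle\delta_\emptyset,O'_Z\delta_\emptyset\rangle$. Therefore
$$
\big|\langle u,O'_Zu\rangle-\|u\|^2\langle\delta_\emptyset,O'_Z\delta_\emptyset\rangle\big|\le4\|O'_Z\|\,\|u\|\,\|Q_Zu\|.
$$
Since $Z\supset Y$, we have $\operatorname{dist}(x,Y)\le\rho_x+|Z|$ on the range of $Q_Z$. For $a,\gamma\in(0,1]$, Proposition 1.2(c) thus yields
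$$
\sum_Z\big|\langle u,O'_Zu\rangle-\|u\|^2\langle\delta_\emptyset,O'_Z\delta_\emptyset\rangle\big|\le8e^{4|Y|}e^{-a\operatorname{dist}(x,Y)^\gamma}\|u\|\,\|e^{a\rho_x^\gamma}u\|. \tag{9.4}
$$
With $x=0$, $a=\mu$ and $\gamma=1$, this bound and (ii) prove (A).

For (B), fix $x\in X$ and put $\xi=U^\Lambda O\Omega^\Lambda=\sum_{Z\subset\Lambda}O_Z\delta_\emptyset$. On the support of $O_Z\delta_\emptyset$ we have $\rho_x\le|Z|$. Hence $\|e^{\rho_x}\xi\|\le2e^{4|X|}$. Apply (9.4) to $u=U^\Lambda\Psi_f=f(K^\Lambda)\xi$, with $a=1$ and $\gamma=\zeta$. Since $\|u\|\le1$, assertion (B) follows from (i). ∎
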